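\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs,booktabs,enumerate,esint}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathscr F}
\newcommand{\dd}{\mathrm d}
\newcommand{\data}{\mathcal D}
\newcommand{\osc}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[De Giorgi--Nash--Moser estimates without flows]
{A short proof of the De Giorgi--Nash--Moser estimates for SPDE\lowercase{s} with transport noise}
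\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Agresti, Sauerbrey and Veraar showed that weak solutions to parabolic SPDEs with
bounded measurable diffusion and $C^{3+\delta}$ transport noise are almost surely
H\"older continuous. They remove the noise with a stochastic flow and then invoke
the deterministic De Giorgi--Nash--Moser theorem.

We give a short direct proof, which uses neither of these tools. It\^o's formula,
applied once to a large power and once to a logarithm, shows that the
$L^m$-oscillation of the solution contracts in expectation from one dyadic scale
to the next. Campanato's criterion then concludes. The noise coefficients are never
differentiated, so they may be merely bounded and measurable. The H\"older exponent
is deterministic, and the H\"older norm satisfies a polynomial tail bound.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

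By the work of De Giorgi \cite{DeG}, Nash \cite{Nash} and Moser \cite{Mo60,Mo64},
uniform ellipticity alone forces weak solutions of scalar divergence form equations
to be H\"older continuous. Since nothing beyond measurability is asked of the
coefficients, the result applies when these depend on the unknown, and this makes it
the basic a priori estimate for quasilinear problems. The present note concerns its
stochastic counterpart. The model equation is
\begin{equation}\label{eq:model}
 \dd u=\partial_i(a^{ij}\partial_j u)\,\dd t+b^i_n\partial_i u\,\dd w^n_t
 \quad\text{on }[0,T]\times\T^d,\qquad u(0)=u_0,
\end{equation}
where $(w^n)_{n\ge1}$ are independent Brownian motions and repeated indices are
summed. The coefficients are progressively measurable and, for some
$M,\nu\in(0,\infty)$, satisfy almost surely
\begin{equation}\label{eq:parabolic}
 \sum_{i,j}|a^{ij}|+\sum_i\|b^i\|_{\ell^2}\le M,\qquad
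 \big(a^{ij}-\tfrac12b^i_nb^j_n\big)\xi_i\xi_j\ge\nu|\xi|^2
 \quad\text{for all }t,\ x\text{ and }\xi\in\R^d.
\end{equation}

If the noise contains no derivative of $u$, it can be subtracted off, and H\"older
continuity is inherited from the deterministic theory \cite{HWW,KNP}. Transport
noise scales like the diffusion and cannot be handled in this way. Boundedness of
solutions was obtained by Denis, Matoussi and Stoica \cite{DMS} under a strengthened
parabolicity condition, and by Dareiotis and Gerencs\'er \cite{DG15} under
\eqref{eq:parabolic}. The latter authors went on to prove a weak Harnack inequality
and almost sure continuity at any given point \cite{DG17}. H\"older continuity was
first reached by Agresti, Sauerbrey and Veraar \cite{ASV}, for $b\in C^{3+\delta}$ in
space and with an exponent that may depend on $\omega$. Their proof, the only one we
know of, combines Kunita's theory of flows \cite{Kun}, new estimates for the inverse
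flow, a distributional It\^o--Wentzell formula, stochastic maximal $L^p$-regularity,
the supremum bound of \cite{DG15}, and the deterministic theorem
\cite[Theorem III.10.1]{LSU}.

Our aim is a proof that needs none of these. We use only It\^o's formula, the
Poincar\'e and Gagliardo--Nirenberg inequalities, and Campanato's description of
H\"older spaces. For \eqref{eq:model} the outcome is as follows.

\begin{theorem}[H\"older continuity -- model case]\label{t:intro}
Assume \eqref{eq:parabolic}, and let $u_0\colon\Omega\to C^{\gamma_0}(\T^d)$ be strongly
$\F_0$-measurable for some $\gamma_0>0$. There is $\gamma=\gamma(d,M,\nu,\gamma_0)>0$
such that the weak solution to \eqref{eq:model} belongs to
$C^{\gamma}([0,T]\times\T^d)$ almost surely.
\end{theorem}

Lower order terms, source terms and tail bounds are included in Theorems
\ref{t:qual} and \ref{t:quant}. These contain the main results
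\cite[Theorems 1.1, 3.4 and 3.5]{ASV}, as we check in Remark \ref{r:compare}.
Table \ref{table} gives an overview.

\begin{table}[ht]
\centering
\caption{Regularity of solutions to \eqref{eq:model} under \eqref{eq:parabolic}}
\label{table}
\begin{tabular}{lll}
\toprule
Conclusion & Noise coefficients & Reference\\
\midrule
boundedness & bounded measurable & \cite{DG15}\\
a.s.\ continuity at a given point & bounded measurable & \cite{DG17}\\
H\"older continuity, random exponent & $C^{3+\delta}$ in space & \cite{ASV}\\
H\"older continuity, deterministic exponent & bounded measurable & this note\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Proof strategy for Theorem \ref{t:intro}}
We measure oscillation in $L^m$, for one large but finite $m$, against an exponential
probability weight $\mu_R$ of width $R$. For solutions of \eqref{eq:model} we show
that, given $\varepsilon>0$, every sufficiently large $m$ satisfies
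\begin{equation}\label{eq:idea}
 \E\Big[\inf_{c\in\R}\Big(\int|u(s+R^2)-c|^m\,\dd\mu_{R/2}\Big)^{1/2}\,\Big|\,\F_s\Big]
 \le\varepsilon\,\inf_{c\in\R}\Big(\int|u(s)-c|^m\,\dd\mu_R\Big)^{1/2}.
\end{equation}
Normalize $u$ so that the infimum on the right equals $1$ and is attained at $c=0$.
The weighted $L^m$ energy estimate holds with a constant independent of $m$, so $u$
essentially stays in $[-1,1]$. A logarithmic estimate shows that it also keeps away
from one endpoint, say $1$, by much more than $1/m$. Adding the constant $k/m$ to $u$
then gains a factor $e^{-k/2}$ near $-1$, and costs almost nothing near $1$.

The right-hand side of \eqref{eq:idea} is known at time $s$, so the inequality can
be iterated without adaptedness problems. For small $\varepsilon$, the resulting decay
outweighs the number $R^{-d-2}$ of parabolic cylinders of size $R$. A union bound
then gives Campanato's condition almost surely.

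The two test functions are classical. Powers and logarithms are those of Moser
\cite{Mo60,Mo64}; see also Kruzhkov \cite{Kru} for truncated logarithms, and Serrin
\cite{Ser} for absorbing sources by adding a constant. Combining a weighted mean of
the logarithm with a weighted Poincar\'e inequality is Nash's idea \cite{Nash}. For
SPDEs, the closest work is that of Dareiotis and Gerencs\'er. Proposition
\ref{p:energy} is a weighted variant of the $L^m$-estimates in \cite[Section 3]{DG15}
and uses their truncation, while Proposition \ref{p:log} is a variant of the
logarithmic estimates in \cite[Section 4]{DG17}. What we have not seen elsewhere is
the contraction \eqref{eq:idea}, which replaces both the iteration up to $L^\infty$ and
the Harnack inequality.

\subsection{Open problems}
Three questions are raised in \cite[Subsection 1.2]{ASV}: whether the noise may be
rough, whether the exponent can be deterministic, and whether the H\"older norm has
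moments. Theorem \ref{t:qual} answers the first two affirmatively. Theorem
\ref{t:quant} gives moments of any prescribed order, but with an exponent that
decreases as the order grows. We do not address the dependence of the optimal exponent
on that order, nor regularity at the boundary of a domain.

\subsection{Organization}
Section \ref{sec:prep} contains the estimates at unit scale. In Section \ref{sec:main}
we state the main results and prove them by rescaling.

\subsection*{Notation}
We work on a probability space $(\Omega,\mathcal A,\P)$ with a complete filtration
$(\F_t)_{t\ge0}$, with respect to which the $w^n$ are Brownian motions. All coefficients
and sources are jointly measurable with respect to the progressive and the spatial
Borel $\sigma$-algebras. We fix $T\in(0,\infty)$ and $p,q\in(2,\infty)$ with
\[
 \sigma:=1-\frac2p-\frac dq>0 .
\]
A \emph{weak solution} is an adapted process with paths in $C_tL^2_x\cap L^2_tH^1_x$
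that satisfies the integrated equation when tested with smooth functions of $x$. The
space $C^{\gamma,2\gamma}$ consists of the functions that are $\gamma$-H\"older in time
and $2\gamma$-H\"older in space. A H\"older norm is $+\infty$ if there is no H\"older
representative. Averages are denoted by $\fint$.

\section{Preparatory results}\label{sec:prep}

In this section the spatial domain is $\T^d_L=\R^d/L\Z^d$ with $L\ge1$, and
$\|\cdot\|_\theta$ is the $L^\theta$-norm for Lebesgue measure. Constants $C$ depend
only on $(d,M,\nu,p,q)$ and on the indicated subscripts. It is essential that they
depend \emph{neither on $L$ nor on the exponent $m$}.

\subsection{Weights and function spaces}
Let $|x|_1=\sum_i\operatorname{dist}(x_i,L\Z)$. For $R\in(0,1]$, let $\mu_{R,x}$ be the
probability measure on $\T^d_L$ with density proportional to $e^{-|\cdot-x|_1/R}$. The
normalizing constant lies between $(R/2)^d$ and $(2R)^d$. We abbreviate
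$\mu=\mu_{1,0}$ and $\bar\mu=\mu_{1/2,0}$. Their densities $\eta$ and $\bar\eta$ satisfy
\begin{equation}\label{eq:weights}
 |\nabla\log\eta|+|\nabla\log\bar\eta|\le C,\qquad \bar\eta\le C\eta^2,\qquad\eta\le C .
\end{equation}
We need two inequalities for $\psi\in H^1(\T^d_L)$. The first is Poincar\'e's inequality
\begin{equation}\label{eq:poincare}
 \int\Big|\psi-\int\psi\,\dd\mu\Big|^2\dd\mu\le4\int|\nabla\psi|^2\,\dd\mu ,
\end{equation}
cf.\ \cite{BL}. Since $\mu$ is a product measure, it suffices to check it for $d=1$ and
$\psi(0)=0$. In that case, integration by parts on each half of $[-L/2,L/2]$ gives
$\int\psi^2\dd\mu\le2\int|\psi\psi'|\,\dd\mu$, and \eqref{eq:poincare} follows.

The second comes from the Gagliardo--Nirenberg inequality
\begin{equation}\label{eq:GN0}
 \|\psi\|_{2q/(q-2)}\le C\|\psi\|_2^{1-d/q}\|\psi\|_{H^1}^{d/q},
\end{equation}
whose constant is uniform in $L\ge1$ by scaling. Applying it to $\psi\sqrt\eta$ and
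using H\"older's inequality, we get for every $H\ge0$
\begin{equation}\label{eq:GN}
 \int H\psi^2\,\dd\mu\le C\|H\|_{q/2}\,
 \|\psi\|_{L^2(\mu)}^{2-2d/q}\,\|\psi\|_{H^1(\mu)}^{2d/q}.
\end{equation}
The same holds for $\bar\mu$. Finally, we recall the parabolic form of Campanato's
criterion \cite{Cam,DaP}.

\begin{theorem}[Campanato]\label{t:campanato}
Let $U=(0,T)\times\T^d$, $h\in L^1(U)$, $\gamma\in(0,1/2)$ and $\Xi<\infty$. Suppose that
$\inf_{c\in\R}\fint_P|h-c|\le\Xi\varrho^{2\gamma}$ for every set
\[
 P=\{(t',x')\in U:\ |t'-t|<\varrho^2,\ |x'-x|_\infty<\varrho\},
 \qquad(t,x)\in U,\quad\varrho\in(0,1/2].
\]
Then $\|h\|_{C^{\gamma,2\gamma}(\overline U)}\le C_{\gamma,T}\,(\Xi+\|h\|_{L^1(U)})$.
\end{theorem}

\subsection{The energy estimate}
For the rest of this section, $v$ is a weak solution to
\begin{equation}\label{eq:v}
 \dd v=\big[\partial_i(a^{ij}\partial_jv+f^i)+a^i\partial_iv+f^0\big]\dd t
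 +\big[b^i_n\partial_iv+g_n\big]\dd w^n_t\quad\text{on }[0,T]\times\T^d_L,
\end{equation}
where \eqref{eq:parabolic} holds and $\sum_i|a^i|\le M$. We write
$F^2=\sum_{i=1}^d|f^i|^2+\|g\|_{\ell^2}^2$ and assume that
\begin{equation}\label{eq:H}
 |f^0|\le H(1+|v|),\qquad F^2\le H(1+v^2)
\end{equation}
for a progressively measurable $H\ge0$ that lies in $L^{p/2}(0,T;L^{q/2})$ almost surely.

For $\Phi\in C^2(\R)$ with $\Phi''$ bounded, It\^o's formula reads
\begin{equation}\label{eq:ito}
 \dd\int\Phi(v)\,\dd\mu=\int\big[-\Phi''(v)J+\Phi'(v)K\big]\dd\mu\,\dd t
 +\int\Phi'(v)(b^i_n\partial_iv+g_n)\,\dd\mu\,\dd w^n_t,
\end{equation}
where
\[
 J=(a^{ij}\partial_jv+f^i)\partial_iv-\tfrac12\textstyle\sum_n(b^i_n\partial_iv+g_n)^2,
 \qquad
 K=a^i\partial_iv+f^0-(a^{ij}\partial_jv+f^i)\,\partial_i\log\eta .
\]
As usual (see e.g.\ \cite[Lemma 3.4]{DG17}), one mollifies $v$ in space, applies the
scalar It\^o formula, integrates in $x$, and removes the mollification by dominated
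convergence. The sources in \eqref{eq:H} are admissible in this argument because
$\Gamma=\|H\|_{q/2}\|1+|v|\|^2_{2q/(q-2)}$ is integrable in time, by \eqref{eq:GN0} and
$\sigma>0$. Indeed, this gives $F\in L^2_tL^2_x$. Moreover, the mollifications of $f^0$
and $v$ converge for a.e.\ $t$ in the mutually dual spaces $L^{2q/(q+2)}$ and
$L^{2q/(q-2)}$, and the term containing $f^0$ is dominated by a multiple of $\Gamma$.

By \eqref{eq:parabolic}, \eqref{eq:weights} and Young's inequality,
\begin{equation}\label{eq:JK}
 \tfrac\nu2|\nabla v|^2-CF^2\le J\le C(|\nabla v|^2+F^2),\qquad
 |K|\le C(|\nabla v|+F)+|f^0| .
\end{equation}
For a real exponent $m\ge2$, set
\[
 X_t=\int\big(|v(t)|^m+2^{-m}\big)\dd\mu,\qquad
 D_t=m^2\int|v(t)|^{m-2}|\nabla v(t)|^2\,\dd\mu .
\]

\begin{proposition}[Energy estimate]\label{p:energy}
Suppose that $m^2\|H\|_{L^{p/2}(0,T;L^{q/2})}\le\Lambda$ almost surely, for a constant
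$\Lambda$. Then, as an inequality in $[0,\infty]$,
\[
 \E\Big[X_t+\int_s^tD_{t'}\,\dd t'\,\Big|\,\F_s\Big]\le C_{T,\Lambda}\,X_s,
 \qquad0\le s\le t\le T .
\]
The same is true with $\bar\mu$ in place of $\mu$.
\end{proposition}

\begin{proof}
For $N\ge1$, define $\Phi$ by $\Phi(0)=2^{-m}$, $\Phi'(0)=0$ and
$\Phi''(y)=m(m-1)(|y|\wedge N)^{m-2}$. Then
\begin{equation}\label{eq:Phi}
 (\Phi')^2\le2\Phi\Phi'',\qquad(1+y^2)\Phi''\le5m^2\Phi,\qquad(1+|y|)|\Phi'|\le5m\Phi .
\end{equation}
The first bound follows from $\Phi'(y)^2=2\int_0^y\Phi'\Phi''$, since $\Phi''$ is
nondecreasing in $|y|$. For the second, Taylor's formula and
$\Phi''(\theta y)\ge\theta^{m-2}\Phi''(y)$, $\theta\in[0,1]$, give $y^2\Phi''\le m^2\Phi$.
Hence $\Phi''\le4m^2\Phi$ for $|y|\ge1/2$, and for $|y|\le1/2$ this holds by the choice
of $\Phi(0)$. The third bound is a consequence of the first two.

From \eqref{eq:H}, \eqref{eq:JK}, \eqref{eq:Phi} and Young's inequality we obtain
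\[
 -\Phi''(v)J+\Phi'(v)K\le-\tfrac\nu4\Phi''(v)|\nabla v|^2+C(1+m^2H)\Phi(v).
\]
Let $X^N=\int\Phi(v)\,\dd\mu$ and $D^N=\int\Phi''(v)|\nabla v|^2\dd\mu$. The function
$\psi=\Phi(v)^{1/2}$ satisfies $\|\psi\|^2_{H^1(\mu)}\le X^N+D^N$ by \eqref{eq:Phi}. So
\eqref{eq:GN} and Young's inequality yield
\[
 Cm^2\int H\Phi(v)\,\dd\mu\le\tfrac\nu8(X^N+D^N)+C\big(m^2\|H\|_{q/2}\big)^{q/(q-d)}X^N .
\]
Since $q/(q-d)\le p/2$, formula \eqref{eq:ito} now gives
\[
 \dd X^N+\tfrac\nu8D^N\dd t\le\kappa X^N\dd t+\dd S,\qquad
 \kappa=C\big(1+(m^2\|H\|_{q/2})^{p/2}\big),
\]
with a continuous local martingale $S$. Here $\int_0^T\kappa\le C(T+\Lambda^{p/2})$.
Multiply by $\exp(-\int_s^t\kappa)$ and integrate from $s$ to $t$. The resulting
right-hand side is a nonnegative local martingale starting from $X^N_s$, so its
conditional expectation is at most $X^N_s$. This proves the claim for $(X^N,D^N)$.
As $N\to\infty$, we have $X^N\uparrow X$ and $D^N\uparrow(1-1/m)D$, and monotone
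convergence concludes. The proof for $\bar\mu$ is identical.
\end{proof}

\subsection{Decay of the $L^m$-oscillation}
In this subsection $T=1$ and $H=|f^0|+F^2$.

\begin{definition}
The solution $v$ is \emph{$m$-normalized} if, almost surely,
\[
 \int|v(0)|^m\,\dd\mu\le1\qquad\text{and}\qquad m^2\|H\|_{L^{p/2}(0,1;L^{q/2})}\le1 .
\]
\end{definition}

For such $v$, Proposition \ref{p:energy} with the exponents $m$ and $2$, and
\eqref{eq:GN} with $\psi=1$, give
\begin{equation}\label{eq:bounds}
 \sup_{t\le1}\E X_t+\E\int_0^1D_t\,\dd t+\E\int_0^1\!\!\int|\nabla v|^2\dd\mu\,\dd t\le C,
 \qquad m^2\int_0^1\!\!\int H\,\dd\mu\,\dd t\le C\ \text{ a.s.}
\end{equation}

\begin{proposition}[Logarithmic estimate]\label{p:log}
If $v$ is $m$-normalized and $\mu(v(0)\le0)\ge1/2$ almost surely, then
\[
 \E\int_0^1\mu\big(v(t)>1-m^{-3/4}\big)\,\dd t\le\frac{C}{\sqrt{\log m}} .
\]
\end{proposition}

\begin{proof}
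Fix a nondecreasing $\phi\in C^2(\R)$ with $\phi(y)=-\log(-y)$ for $y\le-1$ and
$\phi(y)=1$ for $y\ge0$. Put $\Psi(y)=\phi(m(y-1))$. For $y\le1-1/m$ we have
$\Psi(y)=-\log m-\log(1-y)$, and thus $\Psi''=(\Psi')^2$. For $y>1-1/m$ we have
$y^{m-2}\ge1/e$. Therefore, on all of $\R$,
\[
 -\log m-|y|\le\Psi\le1,\qquad|\Psi'|\le Cm,\qquad
 |\Psi''-(\Psi')^2|\le Cm^2\min\{1,|y|^{m-2}\}.
\]
With $z=\Psi(v)$, these bounds and \eqref{eq:JK} imply
\[
 -\Psi''(v)J+\Psi'(v)K\le-\tfrac\nu4|\nabla z|^2
 +C\big(1+m^2H+m^2|v|^{m-2}|\nabla v|^2\big).
\]
Set $Z_t=\int z(t)\,\dd\mu$ and $I_t=\int_0^t\int|\nabla z|^2\dd\mu\,\dd t'$. Since
$\Psi\le-\log m$ on $(-\infty,0]$, the hypothesis gives $Z_0\le1-\frac12\log m$. By
\eqref{eq:ito} and \eqref{eq:bounds},
\begin{equation}\label{eq:Z}
 Z_t+\tfrac\nu4I_t\le-\tfrac12\log m+V+S_t,\qquad t\in[0,1].
\end{equation}
Here $V=C+C\int_0^1D_t\,\dd t$ has $\E V\le C$, and the stochastic integral $S$ has
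quadratic variation $\langle S\rangle_1\le C(1+I_1)$. Since $|\nabla z|\le Cm|\nabla v|$,
\eqref{eq:bounds} shows that $\E I_1<\infty$, so $S$ is a square integrable martingale.

Take expectations in \eqref{eq:Z} at $t=1$ and use $\E Z_1\ge-\log m-C$. This gives
$\E I_1\le C\log m$. By It\^o's isometry and \eqref{eq:poincare}, it follows that
\[
 \sup_{t\le1}\E S_t^2+\E\int_0^1\!\!\int|z-Z_t|^2\,\dd\mu\,\dd t\le C\log m .
\]
Using \eqref{eq:Z} again, we have $z+\frac12\log m\le|z-Z_t|+V+|S_t|$. Hence
\[
 \E\int_0^1\!\!\int\big(z+\tfrac12\log m\big)_+\dd\mu\,\dd t\le C\sqrt{\log m}.
\]
Where $v>1-m^{-3/4}$, we have $z\ge\phi(-m^{1/4})=-\frac14\log m$. The claim follows
from Markov's inequality.
\end{proof}

\begin{proposition}[Oscillation decay]\label{p:decay}
For every $\varepsilon>0$ there is $m_0=m_0(\varepsilon,d,M,\nu,p,q)\ge2$ such that, for
all $m\ge m_0$ and all $m$-normalized $v$,
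\[
 \E\,\inf_{c\in\R}\Big(\int|v(1)-c|^m\,\dd\bar\mu\Big)^{1/2}\le\varepsilon .
\]
\end{proposition}

\begin{proof}
After multiplying $v$ by an $\F_0$-measurable sign, we may assume that
$\mu(v(0)\le0)\ge1/2$. Let $B_t=\{v(t)>1-m^{-3/4}\}\cup\{v(t)<-2\}$. By Proposition
\ref{p:log} and $\mu(v(t)<-2)\le2^{-m}X_t$,
\begin{equation}\label{eq:bad}
 \E\int_0^1\mu(B_t)\,\dd t\le C(\log m)^{-1/2}.
\end{equation}
Let $k\ge1$ and $m\ge(2k)^4$, so that $k/m\le\frac12m^{-3/4}$. Distinguishing three cases,
\[
 \Big|v+\frac km\Big|^m\le
 \begin{cases}
 |v|^m\big(1-\frac k{2m}\big)^m\le e^{-k/2}|v|^m & \text{if }-2\le v\le-\frac km,\\[2pt]
 \big(1-\frac12m^{-3/4}\big)^m\le e^{-k} & \text{if }-\frac km\le v\le1-m^{-3/4},\\[2pt]
 |v|^m\big(1+\frac{2k}m\big)^m\le e^{2k}|v|^m & \text{on }B_t,\text{ where }|v|\ge\frac12 .
 \end{cases}
\]
To control the last case, use $\bar\eta\le C\eta^2$ and apply \eqref{eq:GN} with
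$\psi=|v|^{m/2}$ and with $\one_{B_t}\eta$ in the role of $H$:
\[
 \int_{B_t}|v|^m\,\dd\bar\mu\le C\|\one_{B_t}\eta\|_{q/2}(X_t+D_t)
 \le C\mu(B_t)^{2/q}(X_t+D_t).
\]
Thus $Y_t=\int(|v(t)+k/m|^m+2^{-m})\,\dd\bar\mu$ satisfies
\[
 Y_t\le Ce^{-k/2}(1+X_t)+Ce^{2k}\mu(B_t)^{2/q}(X_t+D_t).
\]
Now $v+k/m$ also solves \eqref{eq:v}. Proposition \ref{p:energy} for $\bar\mu$ and the
conditional Jensen inequality give $\E Y_1^{1/2}\le C\,\E Y_t^{1/2}$ for every $t\le1$.
We integrate this over $t$ and use the Cauchy--Schwarz and Jensen inequalities together
with \eqref{eq:bounds} and \eqref{eq:bad}:
\[
 \E Y_1^{1/2}\le Ce^{-k/4}+Ce^k\Big(\E\int_0^1\mu(B_t)^{2/q}\dd t\Big)^{1/2}
 \le Ce^{-k/4}+Ce^k(\log m)^{-1/(2q)}.
\]
Choose first $k$ and then $m_0$ large.
\end{proof}

\section{Stochastic De Giorgi--Nash--Moser estimates}\label{sec:main}

Let $\tau\le T$ be a stopping time. We consider a weak solution $u$ to
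\begin{equation}\label{eq:u}
 \dd u=\big[\partial_i(a^{ij}\partial_ju+f^i)+a^i\partial_iu+a^0u+f^0\big]\dd t
 +\big[b^i_n\partial_iu+b^0_nu+g_n\big]\dd w^n_t
\end{equation}
on $[0,\tau]\times\T^d$, with $u(0)=u_0$.

\begin{assumption}[Coefficients and data]\label{ass}\leavevmode
\begin{enumerate}[\rm(i)]
\item Almost surely, \eqref{eq:parabolic} holds and
$|a^0|+\sum_i|a^i|+\|b^0\|_{\ell^2}\le M$.
\item For some $\gamma_0>0$, $u_0\colon\Omega\to C^{\gamma_0}(\T^d)$ is strongly
$\F_0$-measurable, and almost surely
\[
 \data:=\|u_0\|_{C^{\gamma_0}}+\|f^0\|_{L^{p/2}(0,\tau;L^{q/2})}
 +\sum_{i=1}^d\|f^i\|_{L^p(0,\tau;L^q)}+\|g\|_{L^p(0,\tau;L^q(\ell^2))}<\infty .
\]
\end{enumerate}
\end{assumption}

This is the setting of \cite[Theorem 3.4]{ASV}, with the regularity assumption on $b$
removed. The following results are a priori estimates, valid for any weak solution.

\begin{theorem}[Qualitative estimate]\label{t:qual}
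There is $\bar\gamma>0$, depending only on $(d,M,\nu,p,q)$, such that under Assumption
\ref{ass}
\[
 u\in C^{\gamma,2\gamma}([0,\tau]\times\T^d)\ \text{ almost surely},
 \qquad\gamma=(\bar\gamma\wedge\gamma_0)/3 .
\]
\end{theorem}

\begin{theorem}[Quantitative estimate]\label{t:quant}
For every $r\ge1$ there is $\bar\gamma>0$, depending only on $(d,M,\nu,p,q,r)$, such that
under Assumption \ref{ass} and with $\gamma=(\bar\gamma\wedge\gamma_0)/3$,
\begin{equation}\label{eq:tail}
 \P\big(\|u\|_{C^{\gamma,2\gamma}([0,\tau]\times\T^d)}>\lambda\ell,\ \data<\ell\big)
 \le C\lambda^{-r}\qquad\text{for all }\lambda,\ell>0 .
\end{equation}
The constant $C$ depends only on $(d,M,\nu,p,q,r,\gamma_0,T)$.
\end{theorem}

In particular, if $\data$ is bounded, the H\"older norm has finite moments of every
order less than $r$.

\begin{remark}[Comparison with \cite{ASV}]\label{r:compare}
Since $C^{\gamma,2\gamma}\hookrightarrow C^\gamma$, Theorem \ref{t:qual} implies Theorem
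\ref{t:intro}, and hence \cite[Theorem 1.1]{ASV}. It also gives
\cite[Theorem 3.4]{ASV}, with all the exponents $\bar\gamma_m$ there equal to $\bar\gamma$
and all the stopping times $\tau_m$ equal to $\tau$. Next, \eqref{eq:tail} with $r=1$
yields $\P(\|u\|_{C^\gamma}>k)\le C\ell/k+\P(\data\ge\ell)$. Taking $\ell=2\psi_k$ with
$\psi_k=(k/(2C))^{1/2}$, we obtain
\[
 \P\big(\|u\|_{C^{\gamma}((0,\tau)\times\T^d)}>k\big)\le\psi_k^{-1}+\P(\data>\psi_k),
 \qquad k\ge1 .
\]
This gives \cite[Theorem 3.5]{ASV}, with all the exponents $\delta_k$ there equal to $\gamma$.
\end{remark}

\subsection{Proofs of Theorems \ref{t:qual} and \ref{t:quant}}
Theorem \ref{t:qual} follows from \eqref{eq:tail} with $r=1$ by letting $\lambda\to\infty$
and then $\ell\to\infty$. It remains to prove the quantitative statement.

\begin{proof}[Proof of Theorem \ref{t:quant}]
Let $A=6(d+3)$, and take $m_0$ from Proposition \ref{p:decay} with $\varepsilon=2^{-A}$.
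Enlarge it so that $m_0\ge\max\{p,q,4r,A/\sigma\}$, and set
\[
 \bar\gamma=A/m_0,\qquad\beta=\bar\gamma\wedge\gamma_0=3\gamma,\qquad m=A/\beta .
\]
Then $m\ge m_0$, $\beta\le\sigma<1$ and $\varepsilon^{2/m}=2^{-2\beta}$. From now on $m$ is
fixed, and constants may depend on all the parameters listed in the theorem. We write
$\nn{\cdot}$ for the norm of $L^{m/2}(\Omega)$.

\smallskip
\emph{Step 1 (Reductions).}
Call a solution \emph{reduced} if it is defined for all $t\ge0$ and its data satisfy
$\data\le1$ almost surely, with the norms taken over $(0,\infty)$. For a reduced solution,
\begin{equation}\label{eq:global}
 \sup_{t\le T}\E\|u(t)\|_{L^m(\T^d)}^m\le C .
\end{equation}
This is Proposition \ref{p:energy} with $L=1$, where $\mu$ is comparable to Lebesgue
measure. Indeed, the sources $f^0+a^0u$, $f^i$ and $g+b^0u$ satisfy \eqref{eq:H} with
$H=|f^0|+2F^2+M+2M^2$.

Given any solution $u$ and $\ell>0$, there is a reduced solution $\tilde u$ that equals
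$u/\ell$ on $[0,\tau]$ on the event $\{\data<\ell\}$. To construct it, let $\data(t)$ be
defined like $\data$, with $t\wedge\tau$ in place of $\tau$. This process is continuous and
adapted, so $\rho=\tau\wedge\inf\{t:\data(t)\ge\ell\}$ is a stopping time. Put
\[
 \tilde u(t)=\ell^{-1}\one_{\{\data(0)<\ell\}}u(t)\quad(t\le\rho),\qquad
 \tilde u(t)=e^{\nu(t-\rho)\Delta}\tilde u(\rho)\quad(t>\rho).
\]
After time $\rho$ we thus have $a=\nu\,\mathrm{Id}$, and all other coefficients and sources
vanish. Assumption \ref{ass}(i) is preserved, since \eqref{eq:parabolic} forces $d\nu\le M$.

We claim that it suffices to prove
\begin{equation}\label{eq:goal}
 \E\|u\|^{m/2}_{C^{\gamma,2\gamma}([0,T]\times\T^d)}\le C
 \qquad\text{for reduced solutions with }a^0=0\text{ and }b^0=0 .
\end{equation}
Applied to $\tilde u$, this gives \eqref{eq:tail} with the bound $C\lambda^{-m/2}$ whenever
$a^0=0$ and $b^0=0$. In general, regard $a^0u$ and $b^0u$ as additional sources. As
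$m\ge p\vee q$, the new data have size
$\data'\le\data+C\|u\|_{L^m((0,\tau)\times\T^d)}$. By \eqref{eq:global} for $\tilde u$,
$\data'$ is almost surely finite and
$\P(\data'\ge\sqrt\lambda\,\ell,\ \data<\ell)\le C\lambda^{-m/2}$. On the other hand, the
case already treated gives
\[
 \P\big(\|u\|_{C^{\gamma,2\gamma}([0,\tau]\times\T^d)}>\lambda\ell,\
 \data'<\sqrt\lambda\,\ell\big)\le C\lambda^{-m/4}.
\]
Since $m\ge4r$, adding these bounds proves \eqref{eq:tail} for $\lambda\ge1$, and the case
$\lambda<1$ is trivial. In the remaining steps, $u$ is as in \eqref{eq:goal}.

\smallskip
\emph{Step 2 (Rescaling).}
For $R\in(0,1]$ define the oscillation
\[
 \osc_R(t,x)=\inf_{c\in\R}\|u(t)-c\|_{L^m(\mu_{R,x})}.
\]
Fix $R$, $s\in[0,T]$ and $x\in\T^d$. Let $N=\osc_R(s,x)+m^2R^\sigma$, which is almost
surely finite by \eqref{eq:global}. Let $c$ be the first rational number, in a fixed
enumeration, with $\|u(s)-c\|_{L^m(\mu_{R,x})}\le N$. Both $N$ and $c$ are
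$\F_s$-measurable. Therefore
\[
 v(t,y)=\frac{u(s+R^2t,\,x+Ry)-c}{N},\qquad(t,y)\in[0,1]\times\T^d_{1/R},
\]
solves \eqref{eq:v} for the filtration $(\F_{s+R^2t})_t$ and the Brownian motions
$R^{-1}(w^n_{s+R^2t}-w^n_s)$. Its coefficients are $a^{ij}$, $b^i$, $Ra^i$, and its
sources are $R^2f^0/N$, $Rf^i/N$, $Rg/N$, all evaluated at $(s+R^2t,x+Ry)$. The change of
variables turns $\mu_{R,x}$ and $\mu_{R/2,x}$ into $\mu$ and $\bar\mu$. Since
$\data\le1$, the function $H$ associated with $v$ satisfies
\[
 \|H\|_{L^{p/2}(0,1;L^{q/2})}\le R^{2-\frac4p-\frac{2d}q}\max\{N^{-1},N^{-2}\}
 =R^{2\sigma}\max\{N^{-1},N^{-2}\}\le m^{-2}.
\]
Thus $v$ is $m$-normalized. This remains true under $\P(\,\cdot\,|E)$ for every
$E\in\F_s$ of positive probability. So Proposition \ref{p:decay} and the bound on
$\E X_t$ in \eqref{eq:bounds} hold conditionally on $\F_s$. Multiplying by $N^{m/2}$ and
taking expectations, with Jensen's inequality in the second case, we find
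\begin{align}
 \nn{\osc_{R/2}(s+R^2,x)}&\le2^{-2\beta}\big(\nn{\osc_R(s,x)}+m^2R^\beta\big),
 \label{eq:contract}\\
 \nn{\,\|u(t)-c\|_{L^m(\mu_{R,x})}}&\le C\big(\nn{\osc_R(s,x)}+R^\beta\big),
 \qquad t\in[s,s+R^2].\label{eq:persist}
\end{align}

\smallskip
\emph{Step 3 (Decay over dyadic scales).}
Let $\Theta(R)=\sup_{t\le T,\,x\in\T^d}\nn{\osc_R(t,x)}$. Then $\Theta(1)\le C$ by
\eqref{eq:global}. We claim that
\[
 \Theta(R/2)\le2^{-2\beta}\,\Theta(R)+CR^\beta,\qquad R\in(0,1].
\]
For times $t\ge R^2$, use \eqref{eq:contract} with $s=t-R^2$. For times $t<R^2$, use
\eqref{eq:persist} with $s=0$, together with $\mu_{R/2,x}\le C\mu_{R,x}$ and
$\osc_R(0,x)\le\|u_0-u_0(x)\|_{L^m(\mu_{R,x})}\le CR^\beta$. This proves the claim. By
induction,
\begin{equation}\label{eq:Theta}
 \Theta(R)\le CR^\beta\qquad\text{for }R\in\{1,\tfrac12,\tfrac14,\dots\}.
\end{equation}

\smallskip
\emph{Step 4 (Conclusion).}
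For dyadic $R\le1$, let $\mathcal Q_R$ be the family of cylinders
\[
 Q=[s,s+R^2]\times\{y\in\T^d:|y-x|_\infty\le R\},\qquad
 s\in\tfrac12R^2\Z\cap[0,T],\quad x\in R\Z^d/\Z^d .
\]
It has at most $CR^{-d-2}$ members. Let $c_Q$ be the random constant $c$ of Step 2 for the
parameters $(R,s,x)$. On the spatial section of $Q$, the density of $\mu_{R,x}$ is at least
$R^{-d}/C$. So \eqref{eq:persist}, \eqref{eq:Theta} and Minkowski's inequality give
$\nn{\fint_Q|u-c_Q|}\le CR^\beta$. Since $(\beta-2\gamma)m/2=A/6=d+3$, the random variable
\[
 \Xi=\sup_{R}\ \sup_{Q\in\mathcal Q_R}R^{-2\gamma}\fint_Q|u-c_Q|
\]
satisfies
\[
 \E\,\Xi^{m/2}\le C\sum_{R\text{ dyadic}}R^{-d-2}R^{d+3}\le C .
\]
Every set $P$ as in Theorem \ref{t:campanato} lies in some $Q\in\mathcal Q_R$ with
$2\varrho\le R<4\varrho$, and then $|Q|\le C|P|$. Hence, almost surely,
\[
 \|u\|_{C^{\gamma,2\gamma}([0,T]\times\T^d)}\le C\big(\Xi+\|u\|_{L^1((0,T)\times\T^d)}\big).
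\]
The H\"older representative agrees with $u(t)$ for every $t$, because $u$ is continuous in
$L^2(\T^d)$. Together with \eqref{eq:global}, this proves \eqref{eq:goal} and the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASV} A.~Agresti, M.~Sauerbrey and M.~Veraar,
\emph{A stochastic flow approach to De Giorgi--Nash--Moser estimates for SPDEs with smooth
transport noise}, arXiv:2511.12692 (2025).

\bibitem{BL} S.~Bobkov and M.~Ledoux,
\emph{Poincar\'e's inequalities and Talagrand's concentration phenomenon for the exponential
distribution}, Probab. Theory Related Fields \textbf{107} (1997), 383--400.

\bibitem{Cam} S.~Campanato,
\emph{Propriet\`a di h\"olderianit\`a di alcune classi di funzioni},
Ann. Scuola Norm. Sup. Pisa (3) \textbf{17} (1963), 175--188.

\bibitem{DaP} G.~Da Prato,
\emph{Spazi $\mathcal L^{(p,\theta)}(\Omega,\delta)$ e loro propriet\`a},
Ann. Mat. Pura Appl. (4) \textbf{69} (1965), 383--392.

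\bibitem{DG15} K.~Dareiotis and M.~Gerencs\'er,
\emph{On the boundedness of solutions of SPDEs},
Stoch. Partial Differ. Equ. Anal. Comput. \textbf{3} (2015), 84--102; arXiv:1312.3843.

\bibitem{DG17} K.~Dareiotis and M.~Gerencs\'er,
\emph{Local $L_\infty$-estimates, weak Harnack inequality, and stochastic continuity of
solutions of SPDEs}, J. Differential Equations \textbf{262} (2017), 615--632;
arXiv:1503.04472.

\bibitem{DeG} E.~De Giorgi,
\emph{Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli
regolari}, Mem. Accad. Sci. Torino Cl. Sci. Fis. Mat. Nat. (3) \textbf{3} (1957), 25--43.

\bibitem{DMS} L.~Denis, A.~Matoussi and L.~Stoica,
\emph{$L^p$ estimates for the uniform norm of solutions of quasilinear SPDE's},
Probab. Theory Related Fields \textbf{133} (2005), 437--463.

\bibitem{HWW} E.~P.~Hsu, Y.~Wang and Z.~Wang,
\emph{Stochastic De Giorgi iteration and regularity of stochastic partial differential
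equations}, Ann. Probab. \textbf{45} (2017), 2855--2866.

\bibitem{Kru} S.~N.~Kruzhkov,
\emph{A priori estimates and certain properties of the solutions of elliptic and parabolic
equations}, Mat. Sb. (N.S.) \textbf{65} (1964), 522--570.

\bibitem{KNP} S.~Kuksin, N.~Nadirashvili and A.~Piatnitski,
\emph{H\"older estimates for solutions of parabolic SPDEs},
Theory Probab. Appl. \textbf{47} (2003); arXiv:2110.00951.

\bibitem{Kun} H.~Kunita,
\emph{Stochastic flows and stochastic differential equations},
Cambridge University Press, 1990.

\bibitem{LSU} O.~A.~Ladyzhenskaya, V.~A.~Solonnikov and N.~N.~Ural'tseva,
\emph{Linear and quasi-linear equations of parabolic type},
American Mathematical Society, 1968.

\bibitem{Mo60} J.~Moser,
\emph{A new proof of De Giorgi's theorem concerning the regularity problem for elliptic
differential equations}, Comm. Pure Appl. Math. \textbf{13} (1960), 457--468.

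\bibitem{Mo64} J.~Moser,
\emph{A Harnack inequality for parabolic differential equations},
Comm. Pure Appl. Math. \textbf{17} (1964), 101--134.

\bibitem{Nash} J.~Nash,
\emph{Continuity of solutions of parabolic and elliptic equations},
Amer. J. Math. \textbf{80} (1958), 931--954.

\bibitem{Ser} J.~Serrin,
\emph{Local behavior of solutions of quasi-linear equations},
Acta Math. \textbf{111} (1964), 247--302.

\end{thebibliography}

\end{document}
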